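# Planar semi-discrete optimal transport in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kitagawa showed that optimal transport to $K$ points can be solved up to mass error $\varepsilon$ in $O(K^3/\varepsilon)$ iterations. We give a deterministic scheme with $O(\log(K/\varepsilon))$ iterations for the quadratic, reflector and refractor costs. For the quadratic cost in the plane its total running time is $K^{1+o(1)}\operatorname{polylog}(1/\varepsilon)$. The previous high-accuracy bounds were at least cubic in $K$. In dimension $d$ the time is essentially the worst-case time to build one power diagram. As a consequence, planar least-squares matching of $n$ points with polynomially bounded integer coordinates can be solved exactly in time $n^{1+o(1)}$. We also give a logarithmic iteration bound, with an absolute constant, for every cost in Kitagawa's theorem.

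## 1. Problem and results

Let $\mu$ be a probability measure on $\Omega$, and let $\nu=\sum_{j=1}^K f_j\delta_{y_j}$ be a probability measure with $K\ge2$. Write $c_j(x)=c(x,y_j)$. For $\psi\in\mathbb R^K$ define the potential, the *slacks* and the cell masses by
$$\phi_\psi=\max_j(\psi_j-c_j),\qquad s^\psi_j=\phi_\psi-\psi_j+c_j\ge0,\qquad G_j(\psi)=\mu\{s_j^\psi=0\}.$$
We use two nondegeneracy conditions, each for all $i\ne j$:

* **(N)** $\mu\{c_i-c_j=t\}=0$ for every $t\in\mathbb R$.
* **(N$_\Lambda$)** $\mu\{c_i-c_j\in I\}\le\Lambda|I|$ for every interval $I$, where $\Lambda\ge1$.

Under (N), sending the cell $\{s_j^\psi=0\}$ to $y_j$ is an optimal map from $\mu$ to $\sum_jG_j(\psi)\delta_{y_j}$. The problem solved in [1] is to find, for $0<\varepsilon<1/2$, a vector $\psi$ with
$$\max_j|G_j(\psi)-f_j|<\varepsilon.\tag{1}$$

The hypotheses of [1] imply (N$_\Lambda$) for some $\Lambda$. Indeed, the density is bounded there, and the twist condition makes $c_i-c_j$ a local coordinate on a compact set. For the quadratic cost and a bounded density on a cube, $\{c_i-c_j\in I\}$ is a slab, so $\Lambda=O(1/\min_{i\ne j}|y_i-y_j|)$.

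### Previous results

* Kitagawa [1], following Caffarelli, Kochengin and Oliker, obtains (1) in $O(K^3/\varepsilon)$ iterations of $K$ steps each. He assumes the strong Ma–Trudinger–Wang (MTW) condition and $c$-convex domains, and the constant depends on the data. Mérigot and Thibert [2] prove a bound $O(K^3/\varepsilon)$ without MTW.
* Kitagawa, Mérigot and Thibert [3] prove global linear and local superlinear convergence of a damped Newton method, under MTW-type and connectedness hypotheses. The rate depends on $K$ and on the data.
* Agarwal, Raghvendra, Shirzadian and Yao compute a plan with cost within $\varepsilon$ of optimal in time $K^{O(d)}\log(1/\varepsilon)$ [4]. For the planar quadratic cost they obtain $O(K^4\log K\log(1/\varepsilon))$ [5]. They use an oracle for the mass of a simple region.
* A general cutting-plane method [6], applied to the dual problem, builds about $K$ diagrams. Up to logarithms, this gives time $K^3+K^{\lceil d/2\rceil+1}$ for the quadratic cost.
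* Earlier near-linear algorithms for general point sets, such as those in [4, 7], depend polynomially on $1/\varepsilon$.
* For exact least-squares matching of $n$ planar integer points, the best bound I know is $n^{3/2}$ up to logarithms. Lahn and Raghvendra [8] discuss this barrier as an open problem and obtain $n^{5/4}$ for approximate matching. For histograms on a full grid, separability of the cost gives a faster reduction to minimum-cost flow [9].

### New results

Fix $d$ and $A\ge1$, and let $\Omega\subset Q=[-1,1]^d$. Call the cost **linearizable** if there are given affine functions $\alpha_j$, with $|\alpha_j|\le A$ on $Q$, such that one of the following holds.

* **(A)** $c_j=c_0+\alpha_j$, with $c_0$ bounded and independent of $j$.
* **(B)** $\alpha_j\ge1/A$ on $\Omega$, and either $c_j=-\log\alpha_j$ for all $j$ or $c_j=\log\alpha_j$ for all $j$.

Case (A) contains $|x-y|^2$. Case (B), with $\Omega\subset S^2$ and $d=3$, contains the far-field reflector cost $-\log(1-\langle x,y\rangle)$ that motivated [1], as well as the far-field refractor cost.

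We count real arithmetic operations and comparisons, and in case (B) also exponentials. As in [4, 5], we access $\mu$ through an oracle. It returns the mass of a set defined by $O_d(1)$ strict or weak linear inequalities. For the uniform measure on $Q$, for example, a call takes $O(1)$ operations.

**Theorem 1.** *Fix $d$, $A$ and $\delta>0$. There is $C=C(d)$ such that, for linearizable costs, a deterministic scheme performs either task below in $O(L)$ iterations, with*
$$O\big(K^{\lceil d/2\rceil+\delta}L^{C}\big)$$
*operations and oracle calls in total. For $d\le2$ the total is $K^{1+o(1)}L^C$.*

*(a) Under (N$_\Lambda$), with $L=\log(K\Lambda/\varepsilon)$, it finds $\psi$ satisfying (1).*

*(b) For arbitrary $\mu$, with $L=\log(K/\varepsilon)$, it finds a plan with marginals exactly $\mu$ and $\nu$ whose cost is within $\varepsilon$ of optimal.*

No smoothness of $\mu$, and no convexity or connectedness of its support, is needed. The exponent $1$ in the plane is optimal, since $K$ weights must be output. For the reflector problem the exponent is $2+\delta$, against $3$ for cutting planes.

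**Corollary 2.** *Consider quadratic-cost transport between two sets of at most $n$ points of $\mathbb Z^2\cap[-B,B]^2$, each carrying integer masses of total $U$. An exactly optimal integral plan can be found deterministically in $n^{1+o(1)}\log^{O(1)}(2BU)$ operations.*

Theorem 1 does not cover every MTW cost. The next result does.

**Theorem 3.** *For arbitrary measurable costs $c_j:\Omega\to\mathbb R$ satisfying (N), and any starting vector, (1) is reached within $\lceil\frac43K^3\log(2/\varepsilon)\rceil$ iterations. Each iteration computes the cell masses and approximately solves one monotone scalar equation.*

This replaces the $1/\varepsilon$ of [1, 2] by a logarithm. It also removes all geometric hypotheses and all dependence on the data. The proof adapts an argument from matrix and frame scaling [10, 11].

Theorem 1 is a worst-case result. Its exponent $C$ is large, and I make no claim about practical speed. For a fixed instance and $\varepsilon\to0$, the methods of [3, 5, 6] depend more mildly on $\varepsilon$.

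### Method

Solving a transport problem whose costs are within a constant factor of the current slacks removes a constant fraction of the duality gap. This is in the spirit of cost scaling, as in [4], and of boosting approximate dual solvers [12].

The main new ingredient is Proposition 5: the slacks are approximated by distances in a directed graph about as small as the power diagram. Its proof uses nets in Thompson's metric on a cone. Related nets appear in convex approximation through Macbeath regions and Hilbert geometry [13], and the neighbour search below borrows from navigating nets [14].

## 2. Quoted tools

Implicit constants may depend on $d,A,\delta$. Put $S=K^{\lceil d/2\rceil}$. Let $a_1,\dots,a_K$ be affine functions on $\mathbb R^d$, and let $\Phi=\max_ja_j$.

**(T1)** In $O(S+K\log K)$ operations one can triangulate $Q$ into $O(S)$ simplices, on each of which $\Phi$ is affine. This is Chazelle's convex hull algorithm followed by the bottom-vertex triangulation [15].

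**(T2)** After $O(SK^\delta)$ preprocessing, one can compute $\Phi(x)$ and a maximizing index in $\log^{O(1)}K$ operations per query. This is ray shooting in a polyhedron in $\mathbb R^{d+1}$. For $d\le2$, planar point location needs only $O(K\log K)$ preprocessing [16].

**(T3)** Fix $m$. Let $\mathcal B\subset[-R,R]^m$ be a convex body that contains a unit cube and is given by a separation oracle. With $\log^{O(1)}(2+R)$ operations and calls, one can find a point $Z$ and an origin-centred ellipsoid $\mathcal E$ with
$$Z+\tfrac1{m(m+1)}\mathcal E\subset\mathcal B\subset Z+\mathcal E.$$
This is Löwner–John rounding by the ellipsoid method [17, Theorem 4.6.1].

**(T4)** Consider a graph with $M$ arcs, integer demands and capacities bounded by $U$, and integer costs bounded in absolute value by $U'$. An integral minimum-cost flow can be computed deterministically in time $M^{1+o(1)}\log U\log U'$ [18, Theorem 1.1].

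## 3. A sparse network for the slacks

In this section $|a_j|\le1$ on $Q$. Write $a_j(x)=\langle\xi_j,x\rangle+b_j$, so that $\|\xi_j\|_1+|b_j|\le1$.

Put $m=d+2$. On points $Z=(z,r,w)\in\mathbb R^d\times\mathbb R\times\mathbb R$, consider the family $\mathcal L$ of linear forms
$$w\pm z_l\quad(1\le l\le d),\qquad \ell_j(Z)=r-\langle\xi_j,z\rangle-b_jw\quad(1\le j\le K).$$
Their only common zero is the origin. Let $\mathcal C$ be the cone on which they are all nonnegative. It is the closed cone over the epigraph of $\Phi|_Q$.

Write $X\preceq Y$ if $Y-X\in\mathcal C$. This is a partial order. One query to (T2), at $z/w$, decides membership in $\mathcal C$ and returns a violated form if there is one. (The case $w\le0$ is immediate.) We call this a *cone test*.

Let $E=(0,2,1)$. Each $\ell\in\mathcal L$ satisfies $1\le\ell(E)\le3$ and $|\ell(Z)|\le2\|Z\|_\infty$. Hence
$$Z\preceq2\|Z\|_\infty E.\tag{2}$$

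**Lemma 4.** *Let $n\ge1$ be an integer, and let $T$ be a finite subset of $\mathcal I=\{Z:E\preceq Z\preceq2^nE\}$. Given the triangulation (T1), one can build an acyclic digraph whose vertices include $T$, such that for $X,Y\in T$,*
$$2X\preceq Y\ \Longrightarrow\ \text{there is a path from $X$ to $Y$}\ \Longrightarrow\ X\preceq Y.$$
*Apart from one sort, the construction uses $(|T|+S)\,O(n^{3m+1})$ operations and cone tests. The size of the graph obeys the same bound.*

**Proof.** On the interior of $\mathcal C$ use Thompson's metric
$$\rho(X,Y)=\max_{\ell\in\mathcal L}\big|\log\big(\ell(X)/\ell(Y)\big)\big|.$$
The inequality $\rho(X,Y)\le\log t$ means that $X\preceq tY$ and $Y\preceq tX$, so two cone tests decide it. Put
$$q=1+\frac1{8(n+1)},\qquad\gamma=\log q.$$
Then $q^{4n+4}\le e^{1/2}<2$.

*Step 1: packing.* A $\rho$-ball of radius $3$ contains only $O(n^m)$ points with pairwise distances greater than $\gamma$.

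To see this, let $Z$ be the centre and use the norm $\|V\|=\max_\ell|\ell(V)|/\ell(Z)$. The points have norm at most $e^3$, and their differences have norm at least $e^{-3}\gamma$. Comparing volumes bounds their number by $(1+2e^6/\gamma)^m$.

*Step 2: covering.* To a $d$-simplex of (T1) with vertices $v_0,\dots,v_d$, associate the $m$ generators
$$(v_0,\Phi(v_0),1),\ \dots,\ (v_d,\Phi(v_d),1),\ (0,1,0).$$
By (2), each generator $V$ satisfies $0\preceq V\preceq2E$.

Let $Z=(z,r,w)\in\mathcal I$, and choose a simplex containing $z/w$. Since $\Phi$ is affine on it, $Z$ is a combination of its generators. The first $d+1$ coefficients are $w$ times the barycentric coordinates of $z/w$, and the last is $\min_j\ell_j(Z)$. All of them lie in $[0,3\cdot2^n]$.

Put $\tau=(q-1)/2$. Let $\Gamma$ consist of the numbers $\frac{\tau}{2m}(1+\tau)^k$, $k\ge0$, up to the first one exceeding $3\cdot2^n$. Then $|\Gamma|=O(n^2)$. Rounding each coefficient of $Z$ up to $\Gamma$ gives a point $Z'$ with
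$$Z\preceq Z'\preceq(1+\tau)Z+\tau E\preceq qZ.$$

For every simplex, form all combinations of its generators with coefficients in $\Gamma$, and keep those between $E$ and $2^{n+1}E$. Let $P$ consist of these points and of $T$, with duplicates removed by sorting. Then $|P|=O(|T|+Sn^{2m})$, and every point of $\mathcal I$ is within distance $\gamma$ of $P$.

*Step 3: a net and its neighbour lists.* For $X,Y\in P$ and $0\le k\le n+1$, put
$$X^{(k)}=X+(2^k-1)E,\qquad\rho_k(X,Y)=\rho(X^{(k)},Y^{(k)}).$$
Then $\rho_0=\rho$, and
$$\rho_{k+1}\le\rho_k\le\rho_{k+1}+\log2,\qquad\rho_{n+1}\le\log2.\tag{3}$$
The first inequality holds because adding the same positive number to both terms of a ratio moves it towards $1$. The second follows from $X^{(k)}\preceq X^{(k+1)}\preceq2X^{(k)}$. The last follows from $2^{n+1}E\preceq X^{(n+1)}\preceq2^{n+2}E$.

Let $R_k=\log4+k\gamma$. For $k=n+1,n,\dots,0$, make two passes through $P$.

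* The first pass builds a set $\mathcal N_k$. Add $X$ to it unless a point already chosen is within $\rho_k$-distance $\gamma$. Record a representative $\pi_k(X)\in\mathcal N_k$ with $\rho_k(X,\pi_k(X))\le\gamma$.
* The second pass computes the lists $\mathcal A_k(X)=\{Z\in\mathcal N_k:\rho_k(X,Z)\le R_k\}$.

By Step 1, every list has size $O(n^m)$. So does $\mathcal N_{n+1}$, and we treat that level by exhaustive comparison.

For $k\le n$, file each chosen $Z\in\mathcal N_k$ under $\pi_{k+1}(Z)$. In both passes, compare $X$ only with the points filed under members of $\mathcal A_{k+1}(X)$. No relevant point is missed, because $\rho_k(X,Z)\le R_k$ implies
$$\rho_{k+1}(X,\pi_{k+1}(Z))\le R_k+\gamma=R_{k+1}.$$
Conversely, by (3), each inspected point satisfies $\rho_k(X,Z)\le R_{k+1}+\gamma+\log2\le3$. Thus only $O(n^m)$ points are inspected for each $X$. The total work is $O(|P|n^{m+1})$.

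*Step 4: the graph.* The vertex set is $T\cup\mathcal N_0$. For each vertex $X$ and each $Z\in\mathcal A_0(X)\setminus\{X\}$ that is comparable with $X$, draw an arc from the smaller point to the larger. The graph is acyclic, and a path from $X$ to $Y$ implies $X\preceq Y$.

Now let $X,Y\in T$ satisfy $2X\preceq Y$. Put
$$W_k=X+\frac{2^k-1}{2^n-1}\Big(\frac Y2-X\Big),\qquad0\le k\le n.$$
Then $W_k\preceq W_{k+1}\preceq2W_k$. The second inequality holds because
$$2W_k-W_{k+1}=\frac{2^nX-Y/2}{2^n-1}\in\mathcal C.$$

The point $q^{4k+2}W_k$ lies between $X$ and $Y$, hence in $\mathcal I$. By Steps 2 and 3 it is within $2\gamma$ of some $Z_k\in\mathcal N_0$. That is,
$$q^{4k}W_k\preceq Z_k\preceq q^{4k+4}W_k.$$
Consequently
$$X\preceq Z_0\preceq2X,\qquad Z_k\preceq Z_{k+1}\preceq2q^8Z_k\preceq4Z_k,\qquad Z_n\preceq Y\preceq2Z_n.$$
So consecutive terms of $X,Z_0,\dots,Z_n,Y$ are equal or joined by an arc. ∎

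From now on, $\eta\le1/2$ is a power of two, and $\tilde O$ hides a power of $\log(K/\eta)$ that depends only on $d$. Put $\beta=m(m+1)+1$ and $b=16\beta$.

**Proposition 5.** *Let $x_1,\dots,x_N\in Q$ and $\sigma_{ij}=\Phi(x_i)-a_j(x_i)$. After the preprocessing (T1) and (T2), one can build in $\tilde O(N+S)$ operations an acyclic network with $N$ sources and $K$ sinks, whose source–sink distances $g_{ij}$ satisfy*
$$\sigma_{ij}\le g_{ij}\le12\beta(\sigma_{ij}+\eta).$$
*All arc lengths and all $g_{ij}$ lie in $\eta\mathbb Z\cap[0,b]$.*

**Proof.** Put $X_i=E+\eta^{-1}(x_i,\Phi(x_i),1)$. Then $E\preceq X_i$, $\|X_i\|_\infty\le3/\eta$, and
$$\sigma_{ij}/\eta\le\ell_j(X_i)\le\sigma_{ij}/\eta+3.\tag{4}$$

For each $j$ and each $t\in\{4,8,16,\dots,8/\eta\}$, let
$$\mathcal B_{j,t}=\{Z\in\mathcal C:\ \ell_j(Z)\le t,\ \|Z\|_\infty\le3/\eta\}.$$
This body contains $E+[-\frac12,\frac12]^m$, and cone tests provide a separation oracle for it. Let $Z_{j,t}$ be the centre given by (T3), and put $Y_{j,t}=2\beta Z_{j,t}$.

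If $X\in\mathcal B_{j,t}$, then $Z_{j,t}-(X-Z_{j,t})/(\beta-1)$ lies in $\mathcal B_{j,t}\subset\mathcal C$. This says that $X\preceq\beta Z_{j,t}$. Therefore
$$2X\preceq Y_{j,t}\ \text{ for all }X\in\mathcal B_{j,t},\qquad\ell_j(Y_{j,t})\le2\beta t.\tag{5}$$

By (2) and (5), all the points $X_i$ and $Y_{j,t}$ lie between $E$ and $(12\beta/\eta)E$. Apply Lemma 4 to them with $n=\lceil\log_2(12\beta/\eta)\rceil$, and give all its arcs length $0$. Add a source $i$ with an arc of length $0$ to $X_i$. Add a sink $j$ with an arc of length $2\beta t\eta\le b$ from each $Y_{j,t}$. Every source–sink path then has exactly one arc of positive length.

Suppose a path from source $i$ enters sink $j$ from $Y_{j,t}$. Then $X_i\preceq Y_{j,t}$, so (4) and (5) give $\sigma_{ij}\le2\beta t\eta$. This proves the lower bound.

For the upper bound, let $t$ be the least power of two with $t\ge\sigma_{ij}/\eta+3$. Since $0\le\sigma_{ij}\le2$, we have $4\le t\le8/\eta$. By (4), $X_i\in\mathcal B_{j,t}$. By (5) and Lemma 4, there is a path from $X_i$ to $Y_{j,t}$. Hence $g_{ij}\le2\beta t\eta\le4\beta(\sigma_{ij}+3\eta)$. ∎

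## 4. The scheme

Let the cost be linearizable, and put $D=2A$. Then $|c_i-c_j|\le D$ on $\Omega$. Let $\mathrm{OPT}$ be the optimal transport cost, and define
$$F(\psi)=\sum_jf_j\psi_j-\int\phi_\psi\,d\mu,\qquad\Delta(\psi)=\mathrm{OPT}-F(\psi).$$
Every plan $\Pi$ between $\mu$ and $\nu$ satisfies
$$\int s^\psi\,d\Pi=\operatorname{cost}(\Pi)-F(\psi).\tag{6}$$
Thus $\Delta(\psi)=\inf_\Pi\int s^\psi d\Pi\ge0$, and $\Delta(0)\le D$.

### A finite model of the slacks

**Lemma 6.** *There is a constant $\kappa=\kappa(d,A)\ge1$ with the following property. Given $\psi\in[-D,0]^K$, one can construct disjoint sets $P_1,\dots,P_N$ carrying all of $\mu$, their masses $\mu_i>0$, and a network as in Proposition 5, such that*
$$s_j^\psi(x)\le\kappa(g_{ij}+\eta),\qquad g_{ij}\le\kappa(s_j^\psi(x)+\eta)\qquad(x\in P_i\cap\Omega).\tag{7}$$
*This takes one preprocessing (T1), (T2), and $\tilde O(S)$ further operations and oracle calls.*

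**Proof.** We first linearize.

In case (A), put $\theta=1/(A+D)$ and $a_j=\theta(\psi_j-\alpha_j)$. Then $\Phi-a_j=\theta s_j^\psi$.

In case (B), with $c_j=\mp\log\alpha_j$, put $\theta=e^{-D}/A$ and $a_j=\pm\theta e^{\pm\psi_j}\alpha_j$. On $\Omega$ we have $\theta^2\le|a_j|\le1$ and $\psi_j-c_j=\pm\log(|a_j|/\theta)$. The last expression is an increasing function of $a_j$, with derivative in $[1,\theta^{-2}]$.

In both cases $|a_j|\le1$ on $Q$, and the functions $\sigma_j=\Phi-a_j$ satisfy
$$\sigma_j\le s_j^\psi\le\theta^{-2}\sigma_j\quad\text{on }\Omega.\tag{8}$$

The relatively open simplices of (T1), of all dimensions, partition $Q$. Subdivide each of them according to which of the intervals
$$(0,\eta],\ (\eta,2\eta],\ (2\eta,4\eta],\ \dots,\ (1/2,1]$$
contains each barycentric coordinate $\lambda_l$. This gives $\tilde O(S)$ pieces, each defined by $O(1)$ linear inequalities. Query their masses and discard the null pieces. Choose a point $x_i$ in the closure of each remaining piece $P_i$.

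For $x,x'$ in the closure of one piece, $\lambda_l(x')\le2\lambda_l(x)+\eta$. Each $\sigma_j$ is affine on the simplex, with values in $[0,2]$ at the vertices. Hence, for all $j$,
$$\sigma_j(x')\le2\sigma_j(x)+2(d+1)\eta.\tag{9}$$

Apply Proposition 5 to the points $x_i$. For $x\in P_i\cap\Omega$, (8) and (9) give
$$s_j^\psi(x)\le\theta^{-2}\big(2g_{ij}+2(d+1)\eta\big),\qquad g_{ij}\le12\beta\big(2s_j^\psi(x)+(2d+3)\eta\big).$$
This proves (7). ∎

### One iteration

Given $\psi\in[-D,0]^K$, do the following.

1. Build the model of Lemma 6. Let $M=\tilde O(S)$ be its total number of vertices and arcs.

2. Put $U=\lceil bM^2/\eta\rceil$. By rounding partial sums, replace $(\mu_i)$ and $(f_j)$ by probability vectors $(\tilde\mu_i)$ and $(\tilde f_j)$ with entries in $U^{-1}\mathbb Z$. Each entry moves by at most $1/U$, so
$$\sum_i|\tilde\mu_i-\mu_i|+\sum_j|\tilde f_j-f_j|\le\frac{\eta}{bM}.\tag{10}$$

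3. Compute an uncapacitated minimum-cost flow with supplies $\tilde\mu_i$ and demands $\tilde f_j$. Let $W$ be its cost. Compute dual potentials $p_i^-$ at the sources and $p_j^+$ at the sinks such that
$$p_j^+-p_i^-\le g_{ij},\qquad\sum_j\tilde f_jp_j^+-\sum_i\tilde\mu_ip_i^-=W,\qquad|p^\pm|\le bM.\tag{11}$$

4. Form $\psi+p^+/\kappa$, subtract its largest entry from all entries, and raise every entry below $-D$ to $-D$. Call the result $\psi'\in[-D,0]^K$.

Step 3 takes two calls to (T4), with mass measured in units of $1/U$ and length in units of $\eta$. The first call finds the flow, using capacities $U+1$. These are never reached, because the network is acyclic.

The residual graph has no negative cycle. Add a root with a zero-length arc to every vertex, and let $p$ be the distance from the root. Then $|p|\le bM$. Also, $p$ increases along each original arc by at most the arc's length, with equality on arcs that carry flow. This gives (11).

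The second call computes $p$, by sending one unit from the root to every vertex at minimum cost, with capacities $M$. Every vertex is reached through arcs carrying this flow, and all such arcs are tight for $p$. A traversal therefore recovers $p$.

**Lemma 7.** *With $\tilde O(M)$ further operations, the iteration yields a plan $\Pi$ between $\mu$ and $\nu$ such that*
$$\Delta(\psi)\le\int s^\psi d\Pi\le\kappa^2\big(\Delta(\psi)-\Delta(\psi')+4\eta\big).\tag{12}$$

**Proof.** *The plan.* Decomposing the flow into paths gives a matrix $\tilde\pi$ with marginals $\tilde\mu,\tilde f$, entries in $U^{-1}\mathbb Z$, and $\sum\tilde\pi_{ij}g_{ij}\le W$.

To compute it, visit the vertices in topological order. At each vertex, concatenate the incoming lists of packets (source, amount), and split the result among the outgoing arcs. Each split creates at most one new packet. With balanced trees this takes $O(M\log M)$ operations and leaves $O(M)$ nonzero entries.

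Next, scale down each row whose sum exceeds $\mu_i$, and then each column whose sum exceeds $f_j$. Fill the remaining deficits greedily. By (10), the mass removed, and hence the mass added, is at most $\eta/(bM)$. Since $g_{ij}\le b$, the resulting matrix $\pi$ has marginals $(\mu_i),(f_j)$ and satisfies $\sum\pi_{ij}g_{ij}\le W+\eta$.

Let $\Pi$ send the fraction $\pi_{ij}/\mu_i$ of $\mu|_{P_i}$ to $y_j$. By (6) and (7),
$$\Delta(\psi)\le\int s^\psi d\Pi\le\kappa(W+2\eta).\tag{13}$$

*The gain.* Put $h=p^+/\kappa$. For $x\in P_i\cap\Omega$, (7) and (11) give
$$\phi_{\psi+h}(x)-\phi_\psi(x)=\max_j\big(h_j-s_j^\psi(x)\big)\le\max_j\frac{p_j^+-g_{ij}}\kappa+\eta\le\frac{p_i^-}\kappa+\eta.$$
Integrating, and using (10) and (11), we obtain
$$F(\psi+h)-F(\psi)\ge\frac1\kappa\Big(\sum_jf_jp_j^+-\sum_i\mu_ip_i^-\Big)-\eta\ge\frac W\kappa-2\eta.$$

Subtracting a constant from all weights does not change $F$. Once the largest weight is $0$, raising other weights to $-D$ does not change the potential on $\Omega$, because $|c_i-c_j|\le D$. So $F(\psi')\ge F(\psi+h)$, and
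$$W\le\kappa\big(\Delta(\psi)-\Delta(\psi')+2\eta\big).$$
Substituting this into (13) proves (12). ∎

### Proof of Theorem 1

By (12),
$$\Delta(\psi')\le(1-\kappa^{-2})\Delta(\psi)+4\eta.$$
Start from $\psi=0$. After $\lceil\kappa^2\log(D/\eta)\rceil$ iterations,
$$\Delta(\psi)\le\eta+4\kappa^2\eta\le5\kappa^2\eta.\tag{14}$$
Each iteration consists of one preprocessing, $\tilde O(S)$ further operations and oracle calls, and two flow computations on $\tilde O(S)$ arcs. The integers passed to (T4) have $O(\log(K/\eta))$ bits. The stated running times therefore follow from (T1), (T2) and (T4), provided that $\log(1/\eta)=O(L)$. It remains to choose $\eta$.

**(a)** Suppose $|G_j(\psi)-f_j|\ge\varepsilon$ for some $j$, and put $t=\varepsilon/(2K\Lambda)$. Change $\psi_j$ by $\pm t$. A point can enter or leave cell $j$ only if, for some $k\ne j$, its value of $c_j-c_k$ lies in a specified interval of length $t$. By (N$_\Lambda$), the mass of the cell changes by at most $\varepsilon/2$.

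* If $G_j(\psi)\le f_j-\varepsilon$, raise $\psi_j$ by $t$. The potential rises by at most $t$, and only on the new cell, whose mass is at most $f_j-\varepsilon/2$.
* If $G_j(\psi)\ge f_j+\varepsilon$, lower $\psi_j$ by $t$. The potential rises nowhere, and it falls by $t$ on the new cell, whose mass is at least $f_j+\varepsilon/2$.

In either case $F$ increases by at least $t\varepsilon/2$. Since $F\le\mathrm{OPT}$, it follows that
$$\Delta(\psi)\ge\frac{\varepsilon^2}{4K\Lambda}.$$
Take the largest power of two $\eta$ with $5\kappa^2\eta<\varepsilon^2/(4K\Lambda)$. Then (14) forces (1).

**(b)** Run one more iteration after (14) holds. By (6) and (12), its plan satisfies
$$\operatorname{cost}(\Pi)-\mathrm{OPT}\le\int s^\psi d\Pi\le\kappa^2(5\kappa^2\eta+4\eta)\le9\kappa^4\eta.$$
Take the largest power of two $\eta$ with $9\kappa^4\eta\le\varepsilon$. ∎

### Proof of Corollary 2

Divide coordinates by $B$ and masses by $U$. Run the scheme with the source atoms as the pieces $P_i$. Then (7) follows directly from (8) and Proposition 5, and the network has size $n$ up to logarithmic factors.

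The masses already lie in $U^{-1}\mathbb Z$, so we omit step 2, and the plan of Lemma 7 has entries in $U^{-1}\mathbb Z$. Its cost is a multiple of $1/(UB^2)$. So is $\mathrm{OPT}$, by integrality of the transportation polytope. The proof of Theorem 1(b), with $\varepsilon=1/(3UB^2)$, therefore gives an optimal plan. ∎

## 5. Arbitrary costs: proof of Theorem 3

We use the largest-gap rule of Linial, Samorodnitsky and Wigderson [10], with the step size and analysis of Dadush and Ramachandran [11].

By (N), the maximizing index in $\phi_\psi$ is unique almost everywhere, for every $\psi$. Hence $\sum_jG_j=1$, and $G$ is continuous by dominated convergence.

Put $r=G(\psi)-f$, so that $\sum_jr_j=0$. If (1) fails, sort the entries of $r$. Let $g>0$ be the largest gap between consecutive entries, and let $J$ be the set of indices below that gap. The iteration replaces $\psi$ by $\psi+t\mathbf 1_J$, for any $t>0$ such that
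$$u(t):=\sum_{j\in J}\big(G_j(\psi+t\mathbf 1_J)-G_j(\psi)\big)\in[g/4,\,3g/4].$$

Such a $t$ exists. The function $u$ is continuous and nondecreasing, $u(0)=0$, and
$$\lim_{t\to\infty}u(t)=\sum_{j\notin J}G_j(\psi)\ge\sum_{j\notin J}r_j=\frac1K\sum_{i\in J,\ j\notin J}(r_j-r_i)\ge\frac{K-1}Kg\ge\frac g2.$$

Let $v$ be the resulting change in $r$, and write $u=u(t)$. The cells in $J$ grow and the others shrink. So the entries of $v$ in $J$ are nonnegative with sum $u$, and the others are nonpositive with sum $-u$. Therefore $\langle r,v\rangle\le-gu$ and $\|v\|_2^2\le2u^2$, which gives
$$\|r+v\|_2^2\le\|r\|_2^2-2u(g-u)\le\|r\|_2^2-\tfrac38g^2.$$

The entries of $r$ have mean zero and lie in an interval of length at most $Kg$. Thus $\|r\|_2^2\le K^3g^2/4$, and each iteration multiplies $\|r\|_2^2$ by at most $1-\frac3{2K^3}$.

Initially $\|r\|_2\le\sqrt2$. After $n$ iterations, $\|r\|_\infty\le\sqrt2\,e^{-3n/(4K^3)}$. This is less than $\varepsilon$ once $n\ge\frac43K^3\log(2/\varepsilon)$. ∎
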